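\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}
\newtheorem{rmk}{Remark}
\newtheorem{quest}{Question}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\OP}{\mathrm}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\KO}{\widetilde{KO}}
\newcommand{\TT}{\mathcal{T}}

\title{Exotic smooth structures and symplectic homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, in every even dimension at least $32$, there are closed symplectic manifolds which are symplectically homeomorphic but not diffeomorphic. One of them is flat and K\"ahler, and the homeomorphism is bi-Lipschitz. In particular, a $C^0$-symplectic structure can have inequivalent smoothings. On the same flat manifolds, the identity component of the symplectomorphism group is not $C^0$-closed. The examples are made from commutators of a Dehn twist with cotangent lifts of diffeomorphisms of $S^{11}$, which we transplant into a Darboux ball and shrink to a point. The change of smooth structure is detected by a signature modulo $7$.
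\end{abstract}

\maketitle

\section{Introduction}

Eliashberg \cite{Eliashberg} and Gromov \cite{Gromov} discovered that a diffeomorphism which is a uniform limit of symplectomorphisms is itself symplectic. Their theorem gives a meaning to the word `symplectic' for maps which have no derivative.

\begin{dfn}[Compare \cite{BO}]
A homeomorphism $h\colon X\to X'$ of symplectic manifolds is a \emph{symplectic homeomorphism} if both $h$ and $h^{-1}$ are, near each point, uniform limits of smooth symplectic embeddings. A \emph{$C^0$-symplectic structure} on a topological manifold is a maximal atlas whose transition maps are symplectic homeomorphisms between open subsets of $\RR^{2n}$.
\end{dfn}

Much has been learned about these maps since the work of Oh and M\"uller \cite{OM}. They retain some rigidity: Humili\`ere, Leclercq and Seyfaddini \cite{HLS} proved that the image of a coisotropic submanifold is coisotropic whenever it is smooth. They can also be very flexible \cite{BHS,BO}. As far as we know, however, the \emph{Hauptvermutung} of the subject has remained open: if two closed symplectic manifolds are symplectically homeomorphic, must they be symplectomorphic? In this paper we will see that they need not even be diffeomorphic.

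\begin{dfn}
Let $\zeta=e^{2\pi i/7}$. Embed $\ZZ[\zeta]$ as a lattice in $\CC^3$ by the ring homomorphism $\zeta\mapsto(\zeta,\zeta^2,\zeta^4)$, and let $A$ be the quotient torus. Multiplication by $\zeta$ is a holomorphic isometry of $A$. Let $Y$ be its mapping torus, with circle coordinate $u$. This is a closed flat $7$-manifold with
\[H_1(Y;\ZZ)=\ZZ\oplus\ZZ[\zeta]/(1-\zeta)=\ZZ\oplus\ZZ/7.\]
It is parallelisable, because $TY$ is pulled back from an oriented bundle over the circle. For $n\geq 16$ we define the flat K\"ahler $2n$-manifold
\[X_n=Y\times S^1\times T^{2n-8},\qquad \omega=\omega_A+du\wedge ds+\omega_{\OP{std}},\]
where $s$ is the coordinate on $S^1=\RR/\ZZ$.
\end{dfn}

\begin{mainthm}\label{thm:haupt}
For every $n\geq 16$ there is a closed symplectic manifold $X_n'$ such that:
\begin{enumerate}
\item there is a bi-Lipschitz symplectic homeomorphism $X_n\to X_n'$;
\item $X_n'$ is not diffeomorphic to $X_n$.
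\end{enumerate}
\end{mainthm}

A closed aspherical K\"ahler manifold with virtually solvable fundamental group admits a flat metric \cite{BC}, and by Bieberbach's theorem a closed flat manifold is determined up to diffeomorphism by its fundamental group. This gives the following corollary.

\begin{cor}
The manifold $X_n'$ is symplectically homeomorphic to a flat K\"ahler manifold, but admits no K\"ahler structure.
\end{cor}

Our construction also settles a question about the group $\OP{Symp}(X)$ of a closed symplectic manifold: is its identity component $\OP{Symp}_0(X)$ closed in the $C^0$-topology? The question is recorded in \cite{Buhovsky,Seyfaddini}. Atallah, Mak and Wu \cite{AMW} have shown that the answer is yes for most positive rational surfaces.

\begin{mainthm}\label{thm:closed}
For every $n\geq 16$ there is a sequence in $\OP{Symp}_0(X_n)$ which converges uniformly to a symplectomorphism that is not smoothly isotopic to the identity. In particular, $\OP{Symp}_0(X_n)$ is not $C^0$-closed in $\OP{Symp}(X_n)$.
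\end{mainthm}

Both theorems are proved by shrinking the support of a single family of symplectomorphisms. Let $B\subset\RR^{24}$ denote the open unit ball. For a diffeomorphism $\Gamma$ of a manifold $M$, we write
\[M_\Gamma=(M\times\RR)/\big((x,s)\sim(\Gamma(x),s+1)\big).\]

\begin{prp}[See Section \ref{sct:local} for the proof]\label{prp:local}
There is a smooth family $g_y$, $y\in Y$, of symplectomorphisms of $\RR^{24}$, supported in a compact subset of $B$, with the following property. Embed $B$ smoothly in $T^{24}$, and let $\Gamma(y,w)=(y,g_y(w))$ be the resulting diffeomorphism of $M=Y\times T^{24}$. Then $M_\Gamma\times T^j$ is not diffeomorphic to $Y\times T^{25+j}$ for any $j\geq0$.
\end{prp}

The prime $7$ enters through an example of Milnor \cite[Lemma 9.1]{Milnor}. Write $P^m=S^{m-1}\cup_7e^m$ for the Moore space. Milnor showed that $P^8$ carries a stable vector bundle which is nontrivial, but topologically trivial. In other words, there is a map $P^8\to\Top/O$ whose composite with $\Top/O\to BO$ is essential. We will need the following fact about such maps. Let $\alpha_1$ denote an element of order $7$ in the stable stem $\pi_{11}^s=\pi_{24}(S^{13})\cong\ZZ/504$.

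\begin{prp}[See Section \ref{sct:seven} for the proof]\label{prp:seven}
Let $\nu\colon P^{20}\to\Top/O$ be a map whose composite with $\Top/O\to BO$ is essential. Then the composite
\[P^7\wedge S^{24}\xrightarrow{\ \id\wedge\alpha_1\ }P^7\wedge S^{13}=P^{20}\xrightarrow{\ \nu\ }\Top/O\]
is essential.
\end{prp}

\subsection{Relation to the work of Dimitroglou Rizell and Evans}

Our starting point is an idea of Dimitroglou Rizell and Evans \cite{DRE}. The cotangent lift $\hat\phi$ of a diffeomorphism $\phi$ of $S^m$ does not have compact support, but its commutator $\tau^{-1}\hat\phi\tau\hat\phi^{-1}$ with the Dehn twist does. They use this to carry homotopy classes from $\OP{Diff}(S^m)$ into the compactly supported symplectomorphism group of $T^*S^m$. They detect the resulting classes by their action on parametrised Lagrangian submanifolds, and they point out that this method sees nothing inside a ball.

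We use the same commutators, but we let $\phi$ vary over a Moore space rather than a sphere. The commutator then has a stably nontrivial derivative. This forces a secondary smooth invariant to be nonzero after the support has been moved into a ball. No holomorphic curves are needed.

Several other ingredients are borrowed. Making families of diffeomorphisms of a disc by composition on the other side of Morlet's equivalence is the method of Crowley, Schick and Steimle \cite{CSS1}. They study the derivative map, and recall Milnor's example, in \cite{CSS2}. Re-embedding a diffeomorphism with a twisted framing is the mechanism of the Milnor--Munkres--Novikov pairing, see \cite{ABK}. Casals, Keating and Smith \cite{CKS} introduced a symplectic Gromoll filtration and a unitary form of this pairing, for a nonstandard symplectic structure on a disc. Our corrections of fibrewise symplectomorphisms follow Thurston \cite{Thurston}, and the use of topological rigidity to distinguish smoothings follows Farrell and Jones \cite{FJ1}.

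\section{Preliminaries}

\subsection{Smoothing classes}

For a based complex $K$ we write $\TT(K)=[K,\Top/O]$. The spaces $\Top/O$, $G/O$, $G/\Top$ and $BO$ are infinite loop spaces, compatibly with the natural maps between them \cite{BV}. Thus $\TT$ is the degree zero part of a reduced cohomology theory. In particular, pullback along a map depends only on its stable homotopy class, and does so additively. Each $\alpha\in\pi_k^s$ therefore defines a natural operation $\TT(K)\to\TT(\Sigma^kK)$, which we write as $\nu\mapsto\alpha\cdot\nu$.

Let $N$ be the interior of a compact smooth manifold of dimension at least six, and let $N^+$ be its one-point compactification. If $N$ is closed, this is $N$ with a disjoint basepoint. By Kirby--Siebenmann \cite[Essay IV]{KS}, a second smooth structure on $N$ which agrees with the first outside a compact set has a class in $\TT(N^+)$, with these properties:
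\begin{itemize}
\item[(S1)] the class vanishes if and only if the two structures are concordant relative to the complement of a compact set;
\item[(S2)] if $N$ is open in $N'$ and we extend the second structure by that of $N'$, then the class is pulled back along the collapse map $(N')^+\to N^+$;
\item[(S3)] the image of the class in $\KO(N^+)$ is, up to sign, the difference of the two tangent bundles, identified outside a compact set.
\end{itemize}

\begin{dfn}
Let $\Gamma$ be a compactly supported diffeomorphism of $N$. A \emph{topological trivialisation} of $\Gamma$ is a compactly supported isotopy of homeomorphisms $\Gamma_t$, $t\in[0,1]$, equal to $\id$ near $t=0$ and to $\Gamma$ near $t=1$. Pull back the smooth structure of $N\times(0,1)$ along $(x,t)\mapsto(\Gamma_t(x),t)$. The class of the result is the \emph{smoothing class} $\nu\in\TT(\Sigma N^+)$ of the trivialisation.
\end{dfn}

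\begin{rmk}\label{rmk:der}
Suppose that $TN$ is stably trivialised. Then the derivative of $\Gamma$ defines a class $[D\Gamma]\in[N^+,O]=\KO(\Sigma N^+)$. Both tangent bundles in (S3) are now stably trivialised, and outside a compact set these trivialisations agree, except near $t=1$ where they differ by $D\Gamma$. Hence the image of $\nu$ in $\KO(\Sigma N^+)$ is $\pm[D\Gamma]$.
\end{rmk}

\begin{lma}\label{lma:flat}
Let $\Gamma$ be a compactly supported diffeomorphism of $Y\times B$ which has a topological trivialisation with nonzero smoothing class. Embed $B$ in $T^{24}$ and extend $\Gamma$ by the identity to $M=Y\times T^{24}$. Then $M_\Gamma\times T^j$ is not diffeomorphic to $Y\times T^{25+j}$ for any $j\geq0$.
\end{lma}

\begin{proof}
Put $Z=Y\times T^{25+j}=M\times S^1\times T^j$. The trivialisation induces a homeomorphism $f\colon Z\to M_\Gamma\times T^j$, and hence a second smooth structure on $Z$. By (S2), its class is the pullback of $\nu$ along
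\[Z^+\longrightarrow (Y\times T^{25})^+\longrightarrow Y^+\wedge S^{25}=\Sigma(Y\times B)^+.\]
The first map is a projection, which has a section. The second collapses the torus onto its top cell, and has a stable section. The class is therefore nonzero.

Suppose that $d\colon M_\Gamma\times T^j\to Z$ is a diffeomorphism. By Bieberbach's theorem, every homotopy self-equivalence of $Z$ is homotopic to an affine diffeomorphism, so we may assume that $d\circ f$ is homotopic to the identity. Since $Z$ is closed and flat, of dimension at least five, a homotopy self-equivalence of $Z\times[0,1]$ which restricts to a homeomorphism of the boundary is homotopic to a homeomorphism relative to the boundary \cite{FJ2}. So there is a homeomorphism of $Z\times[0,1]$ which restricts to $\id$ and to $d\circ f$ on the two ends. Pulling back the product smooth structure along it gives a concordance between our two structures on $Z$. This contradicts (S1).
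\end{proof}

\subsection{Open symplectic embeddings in $\CC^{12}$}

Let $\theta$ be the canonical one-form on $T^*S^{11}$. For $\kappa>0$, consider
\[V=\CC\times T^*S^{11},\qquad\Omega_\kappa=\kappa\,\omega_\CC+d\theta.\]
This is the total space of a trivial real vector bundle of rank $13$ over $S^{11}$. Hence $V^+\simeq S^{13}\vee S^{24}$, where the first summand is the inclusion $\iota\colon S^{13}\to V^+$ of a compactified fibre. If $V_0\subset V$ is an open disc bundle, then the collapse map $V^+\to V_0^+$ is a homotopy equivalence. An embedding $V_0\to B$ thus has a collapse map in $\pi_{24}(V^+)$.

\begin{prp}\label{prp:emb}
For every $\kappa>0$ and every bounded open disc bundle $V_0\subset V$, there are embeddings $e_0,e_1\colon V_0\to B$ such that:
\begin{itemize}
\item each $e_i^*\omega_{\OP{std}}$ is a positive constant multiple of $\Omega_\kappa$;
\item their collapse maps satisfy $\gamma_1-\gamma_0=\iota\circ\alpha$, where $\alpha\in\pi_{24}(S^{13})$ has nonzero $7$-primary component.
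\end{itemize}
\end{prp}

\begin{proof}
Rescaling $\CC$, we can take $\kappa=1$. The maps $(z,q,p)\mapsto(rz,q,r^2p)$ multiply $\Omega_1$ by a constant, and shrink $V_0$ towards the zero-section as $r\to0$. We can also rescale $\CC^{12}$. It is therefore enough to embed some neighbourhood of the zero-section in $\CC^{12}$.

By the Gromov--Lees theorem \cite{Gromov,Lees}, every homotopy class of complex trivialisations of $TS^{11}\otimes\CC$ is realised by a Lagrangian immersion $S^{11}\to\CC^{11}$. Choose self-transverse Lagrangian immersions $f_0,f_1$ whose classes differ by a generator of $\pi_{11}(U(11))=\pi_{11}(U)$. Extend them to symplectic immersions $\tilde f_i$ of a neighbourhood of the zero-section in $T^*S^{11}$.

Choose functions $k_i\colon S^{11}\to\RR$ such that $(k_i,f_i)$ is injective. With the appropriate sign, the time-one flow of the Hamiltonian $\pm k_i(q)\,\OP{Im}\,z$ on $V$ sends $(0,q,0)$ to $(k_i(q),q,0)$. Let $e_i$ be this map followed by $\id_\CC\times\tilde f_i$. It is a symplectic immersion which is injective on the zero-section, so it embeds a neighbourhood of the zero-section.

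The collapse maps $\gamma_0$ and $\gamma_1$ have the same degree on the top cell, so their difference is $\iota\circ\alpha$ for some $\alpha$. By the Pontryagin--Thom construction, $\alpha$ is the difference between the classes of $S^{11}$ with the two stable framings
\[De_i\colon TS^{11}\oplus\RR^{13}\to\RR^{24}.\]
These framings differ by the image in $\pi_{11}(O)$ of a generator of $\pi_{11}(U)$, and $\pm\alpha$ is the image of that element under the $J$-homomorphism. The map $\pi_{11}(U)\to\pi_{11}(O)$ is onto after inverting $2$, and $J\colon\pi_{11}(O)\to\pi_{11}^s$ is onto \cite{Adams,Ravenel}.
\end{proof}

\subsection{Proof of Proposition \ref{prp:seven}}\label{sct:seven}

In this proof, all groups of homotopy classes of maps into infinite loop spaces are localised at $7$. Put $C^m=S^m\cup_{\alpha_1}e^{m+12}$ for $m\geq13$. The mapping cone of $\id\wedge\alpha_1$ is $Q=P^7\wedge C^{13}$, and there is a cofibre sequence
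\[C^{19}\longrightarrow Q\xrightarrow{\ c\ }C^{20}\xrightarrow{\ 7\ }C^{20}.\]
Suppose that the proposition fails, so that $\nu$ extends over $Q$.

The $7$-primary part of the cokernel of $J$ vanishes in degrees below $82$ \cite{Ravenel}. Hence $\pi_{19}(G/O)$ and $\pi_{31}(G/O)$ vanish at $7$, and $[C^{19},G/O]=0$. The image of our extension in $[Q,G/O]$ is therefore $c^*\xi$ for some $\xi\in[C^{20},G/O]$. Let $\bar\xi\in[C^{20},G/\Top]$ and $E\in\KO(C^{20})$ be the images of $\xi$. We know two things about them:
\begin{itemize}
\item The composite $\Top/O\to G/O\to G/\Top$ is null, so $c^*\bar\xi=0$. Thus $\bar\xi$ is divisible by $7$.
\item The restriction of $c^*E$ to $P^{20}$ is the bundle defined by $\nu$, which is nonzero. Thus $E|_{S^{20}}$ is not divisible by $7$.
\end{itemize}
We will show that these contradict the signature theorem.

For $21\leq i\leq31$, the integral homotopy group $\pi_i(C^{20})$ is finite of order prime to $7$. So some multiple, prime to $7$, of the inclusion $\Sigma^{18}\CP^1=S^{20}\to C^{20}$ extends over $\Sigma^{18}\CP^7$. We obtain a map
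\[r\colon W=S^{18}\times\CP^7\longrightarrow\Sigma^{18}\CP^7\longrightarrow C^{20}.\]
For a map $\eta\colon C^{20}\to G/\Top$, let $L(\eta)$ be the Hirzebruch class of the underlying topological bundle, and set
\[\OP{sg}(\eta)=\big\langle L(W)\cdot r^*(L(\eta)-1),[W]\big\rangle.\]
This is additive in $\eta$, since cup products vanish in $C^{20}$. It is an integer, since up to sign it is the difference of signatures in the topological normal map to $W$ classified by $\eta\circ r$. As $\bar\xi$ is divisible by $7$, we conclude that
\begin{equation}\label{eq:div}
\OP{sg}(\bar\xi)\in7\,\ZZ_{(7)}.
\end{equation}

We now compute this number. Let $\sigma\in H^{18}(S^{18})$ and $x\in H^2(\CP^7)$ be the standard generators, and write
\[r^*\OP{ch}(E\otimes\CC)=\sigma\,(ax+bx^7).\]
Since $E|_{S^{20}}$ is not divisible by $7$, the number $a$ is a unit in $\ZZ_{(7)}$. By the structure of $K(\CP^7)$, the class $ax+bx^7$ is a polynomial in $t=e^x-1$ with coefficients in $\ZZ_{(7)}$. Substituting $x=\log(1+t)$, we see that the coefficient of $t^7$ is $a/7+b$. Hence
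\[7b\equiv-a\pmod 7.\]

In terms of the Bernoulli numbers,
\[\log\frac{x}{\tanh x}=\sum_{k\geq1}c_k\,\frac{2x^{2k}}{(2k)!},\qquad c_k=2^{2k}(2^{2k-1}-1)\frac{B_{2k}}{2k}.\]
On a space without cup products this gives $L_k(E)=c_k\,\OP{ch}_{2k}(E\otimes\CC)$. From $B_{10}=5/66$ and $B_{16}=-3617/510$ we find
\[\frac{c_5}{7}=\frac{2^8\cdot73}{33}\equiv1,\qquad\frac{c_8}{7}=-\frac{2^{11}\cdot4681\cdot3617}{255}\equiv4\pmod7.\]
The coefficient of $x^6$ in $L(W)=(x/\tanh x)^8$ is $\ell=176/105$, so $7\ell\equiv1\pmod 7$. Therefore
\[\OP{sg}(\bar\xi)=c_5\,a\ell+c_8\,b=\frac{c_5}{7}\,a\,(7\ell)+\frac{c_8}{7}\,(7b)\equiv a-4a=-3a\pmod7.\]
This contradicts \eqref{eq:div}.\qed

\section{Proof of Theorem \ref{thm:haupt}}

We first turn Milnor's bundle into a family of diffeomorphisms of a disc. Next we study its commutator with the Dehn twist and prove Proposition \ref{prp:local}. We then shrink the resulting symplectomorphisms and prove Theorem \ref{thm:haupt}.

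\subsection{Choosing the diffeomorphisms}

Let $U\subset\RR^{11}$ be the closed unit disc. Suppose that $\phi_{y,z}$, $(y,z)\in Y\times\CC$, is a smooth family of diffeomorphisms of $\RR^{11}$, supported in $\{|q|\leq1/2\}$ and equal to the identity for large $|z|$. Its derivative in the $\RR^{11}$-direction defines a class
\[[D\phi]\in[(Y\times\CC\times\RR^{11})^+,O]=\KO(\Sigma^{14}Y^+).\]

\begin{lma}\label{lma:phi}
There is such a family $\phi_{y,z}$, and a map $m\colon P^{20}\to\Sigma^{14}Y^+$, for which $m^*[D\phi]$ is a nonzero element of $\KO(P^{20})\cong\ZZ/7$.
\end{lma}

\begin{proof}
Start with Milnor's map $P^8\to\Top/O$. It lifts to $\Top(11)/O(11)$, because the stabilisation map from this space to $\Top/O$ is at least $11$-connected \cite[Essay V]{KS}. There is an Adams map $P^{20}\to P^8$ which induces an isomorphism on complex $K$-theory \cite{Adams,CN}, and hence on $\KO$. The composite
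\[\Sigma^{12}P^8=P^{20}\longrightarrow P^8\longrightarrow\Top(11)/O(11)\]
is therefore essential in $BO$.

Morlet's theorem \cite[Theorem 4.4]{BL} gives a homotopy equivalence
\[\OP{Diff}_\partial(D^{11})\simeq\Omega^{12}(\Top(11)/O(11)).\]
Under it, the derivative map to $\Omega^{11}O(11)$ corresponds, up to sign, to the looping of $\Top(11)/O(11)\to BO(11)$; see also \cite{CSS2}. Taking the adjoint of the composite above, we get a based map $P^8\to\OP{Diff}_\partial(D^{11})$ whose derivative is nonzero in $[\Sigma^{11}P^8,O]=\KO(P^{20})$.

By Poincar\'e duality, the torsion subgroup of $H_5(Y;\ZZ)$ is $\ZZ/7$. Choose a class in $H^5(Y;\ZZ/7)$ which is nonzero on it. The map $P^6\to K(\ZZ/7,5)$ is $8$-connected and $\dim Y=7$, so this class is represented by a map $Y\to P^6$. We define $\phi$ by the composite
\[(Y\times\CC)^+=\Sigma^2Y^+\longrightarrow\Sigma^2P^6=P^8\longrightarrow\OP{Diff}_\partial(D^{11}),\]
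after a homotopy which makes it smooth and gives it the required support. Then $[D\phi]$ is pulled back from a nonzero class along $\Sigma^{14}Y^+\to P^{20}$.

The space $\Sigma^{14}Y^+$ is $13$-connected, and the stable stems have no $7$-torsion below degree $11$. Its Hurewicz map in degree $19$ is therefore an isomorphism at $7$. Choose an element of order $7$ in $\pi_{19}(\Sigma^{14}Y^+)$ and extend it to a map $m$ on $P^{20}$. The composite $P^{20}\to\Sigma^{14}Y^+\to P^{20}$ is an isomorphism on homology, and so is a homotopy equivalence.
\end{proof}

\subsection{The commutator with the Dehn twist}

Let $\tau$ be the Dehn twist of $T^*S^{11}$. It moves a nonzero covector $v$ along the unit-speed geodesic flow for time $\rho(|v|)$, and is the antipodal map on the zero-section. We choose $\rho\geq 0$ so that $\rho(r)=\pi-r$ near zero, $\rho'<0$ wherever $\rho>0$, and $\rho(r)=0$ for large $r$.

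Regard $U$ as a coordinate disc in $S^{11}$, and let $F$ be the cotangent fibre at a point $q_0\notin U$. By our choice of $\rho$, the map which sends $v\in F$ to the base point of $\tau(v)$ takes an open disc diffeomorphically onto $S^{11}\setminus\{q_0\}$, and takes everything else to $q_0$.

Let $\phi_{y,z}$ be the family from Lemma \ref{lma:phi}. Its cotangent lifts are supported over $U$, where they are given by
\[\hat\phi(q,p)=(\phi(q),D\phi(q)^{-T}p).\]
Following \cite{DRE}, we form the compactly supported symplectomorphisms
\[\Phi_{y,z}=\tau^{-1}\,\hat\phi_{y,z}\,\tau\,\hat\phi_{y,z}^{-1}.\]
Together they make up a compactly supported diffeomorphism
\[\Phi\colon Y\times V\to Y\times V,\qquad\Phi(y,z,v)=(y,z,\Phi_{y,z}(v)).\]
The fibre $\CC\times F$ of $V$ gives an inclusion $\Sigma^{14}Y^+\to\Sigma(Y\times V)^+$, which we again call $\iota$.

\begin{lma}\label{lma:comm}
The diffeomorphism $\Phi$ has a topological trivialisation. Moreover,
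\[\iota^*[D\Phi]=\pm2[D\phi].\]
\end{lma}

\begin{proof}
We first connect $\hat\phi$ to the identity through homeomorphisms of $T^*S^{11}$ supported over $U$. This is done in three steps, each of which depends continuously on $\phi$ and is constant when $\phi=\id$.

First, the path $S(S^TS)^{-t}$, $t\in[0,1]$, joins an invertible matrix $S$ to $S^{-T}$. So we can replace $\hat\phi$ by $(q,p)\mapsto(\phi(q),D\phi(q)p)$.

Second, let $\chi\colon U\to[0,1]$ be a smooth function which equals $1$ for $|q|\leq2/3$ and vanishes near $\partial U$. For $0<t\leq1$ and a homeomorphism $\psi$ of $\RR^{11}$ supported in $\{|q|\leq1/2\}$, put
\[R^t_\psi(q,p)=\left(\psi(q),\ \frac{\psi(q+t\chi(q)p)-\psi(q)}{t\chi(q)}\right).\]
This equals $(q,p)$ when $|q|\geq 2/3$ and $\chi(q)|p|<1/6$, so it extends continuously by the identity where $\chi(q)=0$. It is a homeomorphism, with inverse $R^t_{\psi^{-1}}$. When $\psi=\phi$ is smooth, the family extends continuously to $t=0$ by $(q,p)\mapsto(\phi(q),D\phi(q)p)$.

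Third, we connect $R^1_\phi$ to $R^1_{\id}=\id$ by letting $\psi$ run through the Alexander isotopy $t\phi(\,\cdot\,/t)$.

Let $H_t$ denote the resulting path. The homeomorphism $\tau^{-1}H_t\tau H_t^{-1}$ is supported in $\OP{supp}(\tau)\cup H_t(\OP{supp}(\tau))$. As $(y,z,t)$ varies, these sets stay in a fixed compact set. We have therefore found a topological trivialisation of $\Phi$.

To compute the derivative, fix a stable trivialisation of the tangent bundle of $T^*S^{11}$. The matrix $D\Phi$ is block triangular, so its class is that of the vertical derivative $D\Phi_{y,z}$. Near $F$ the map $\hat\phi^{-1}$ is the identity, and so $\Phi_{y,z}=\tau^{-1}\hat\phi\tau$ there. For $v\in F$, it follows that $D\Phi_{y,z}(v)$ is the matrix of $D\hat\phi$ at $\tau(v)$, taken in the trivialisation pushed forward by $\tau$.

The set $T^*S^{11}|_U$ is contractible, is preserved by $\hat\phi$, and contains its support. Up to homotopy, we can therefore use the coordinate trivialisation instead. In that trivialisation $D\hat\phi$ is block triangular, with diagonal blocks $D\phi(q)$ and $D\phi(q)^{-T}$. Each block represents $[D\phi]$. Finally, taking the base point of $\tau(v)$ identifies the relevant part of $F$ diffeomorphically with $U$. The formula follows.
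\end{proof}

\subsection{Proof of Proposition \ref{prp:local}}\label{sct:local}

For fixed $y$, let $\Phi_y$ denote the diffeomorphism $(z,v)\mapsto(z,\Phi_{y,z}(v))$ of $V$. We begin by making it symplectic. Since $H^1_c(T^*S^{11};\RR)=0$, there are unique compactly supported functions $f_{y,z}$ with $\Phi_{y,z}^*\theta=\theta+df_{y,z}$. Regard them as a function $f_y$ on $V$. Then
\[\Phi_y^*\theta=\theta+df_y+\beta_y,\]
where $\beta_y$ is a compactly supported combination of $dz$ and $d\bar z$. Thus $\Phi_y^*\Omega_\kappa=\Omega_\kappa+d\beta_y$. Because $\omega_\CC\wedge d\beta_y=0$, we have
\[(\Omega_\kappa+t\,d\beta_y)^{12}=12\kappa\,\omega_\CC\wedge(d\theta)^{11}+(d\theta+t\,d\beta_y)^{12}.\]
The last term has compact support and does not involve $\kappa$. For large $\kappa$, the forms $\Omega_\kappa+t\,d\beta_y$ are therefore symplectic for all $y\in Y$ and $t\in[0,1]$. Moser's argument gives a compactly supported isotopy, smooth in $y$, from $\Phi_y$ to a diffeomorphism $\Phi'_y$ which preserves $\Omega_\kappa$.

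Choose a bounded open disc bundle $V_0\subset V$ such that this isotopy and the trivialisation from Lemma \ref{lma:comm} are supported in $Y\times V_0$. Let $\nu\in\TT(\Sigma(Y\times V)^+)$ be the smoothing class of the trivialisation, and let $e_0,e_1$ be the embeddings from Proposition \ref{prp:emb}. Transplanting $\Phi$ and its trivialisation along $\id_Y\times e_i$ gives a topologically trivialised diffeomorphism of $Y\times B$. By (S2), its smoothing class is
\[\nu_i=(\id\wedge\gamma_i)^*\nu\in\TT(\Sigma^{25}Y^+).\]
Hence $\nu_1-\nu_0=\alpha\cdot\iota^*\nu$, and the pullback of this difference along $\Sigma^{11}m$ is $\alpha\cdot m^*\iota^*\nu$.

By Remark \ref{rmk:der} and Lemma \ref{lma:comm}, the image of $m^*\iota^*\nu$ in $\KO(P^{20})$ is $\pm2\,m^*[D\phi]$. This is nonzero by Lemma \ref{lma:phi}. Proposition \ref{prp:seven} now shows that $\alpha_1\cdot m^*\iota^*\nu\neq0$. The group $\TT(P^{20})$ is a $7$-group, so only the $7$-primary component of $\alpha$ acts on it, and that component is a nonzero multiple of $\alpha_1$. We conclude that $\nu_1\neq\nu_0$.

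Choose $i$ with $\nu_i\neq0$, and let $g_y=e_i\,\Phi_y'\,e_i^{-1}$, extended by the identity. Since $e_i$ preserves the symplectic form up to a constant factor, $g_y$ is a symplectomorphism. The diffeomorphism $(y,w)\mapsto(y,g_y(w))$ is smoothly isotopic to the transplant of $\Phi$, so the two have diffeomorphic mapping tori. The proposition follows from Lemma \ref{lma:flat}.\qed

\subsection{Shrinking the support}

Let $\widetilde X=Y\times\RR\times T^{24}$ be the infinite cyclic cover of $X_{16}$, with coordinates $(y,s,w)$, its flat metric, and deck transformation $\Theta(y,s,w)=(y,s+1,w)$. For $0<\epsilon<1/100$, let $\mathcal D_\epsilon$ be the set of smooth functions $\delta\colon\RR\to(0,\epsilon]$ whose first three derivatives are bounded by $\epsilon$ in absolute value. For $\delta\in\mathcal D_\epsilon$, define a diffeomorphism of $\widetilde X$ by
\[\Gamma_\delta(y,s,w)=\big(y,\ s,\ \delta(s)\,g_y(w/\delta(s))\big)\]
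on the set $\{|w|\leq\delta(s)\}$, and by the identity elsewhere. The point of the next lemma is that its bounds do not deteriorate when $\delta$ approaches zero.

\begin{lma}\label{lma:shrink}
If $\epsilon$ is small enough, then for each $\delta\in\mathcal D_\epsilon$ there is a smooth isotopy $\Psi_{\delta,t}$, $t\in[0,1]$, from $\Gamma_\delta$ to a symplectomorphism $\Psi_\delta$ of $\widetilde X$, such that:
\begin{enumerate}
\item $\Psi_{\delta,t}$ moves no point further than $3\sup\delta$;
\item $\Psi_\delta$ and $\Psi_\delta^{-1}$ are Lipschitz, with a constant independent of $\delta$;
\item the value $\Psi_\delta(y,s,w)$ depends only on the restriction of $\delta$ to $[s-\epsilon,s+\epsilon]$;
\item for constant functions $\delta\in(0,\epsilon]$, the maps $\Psi_{\delta,t}$ commute with $\Theta$ and depend smoothly on $\delta$.
\end{enumerate}
\end{lma}

\begin{proof}
Let $\lambda$ be the radial primitive of $\omega_{\OP{std}}$ on $\RR^{24}$. As in Section \ref{sct:local}, the pullback of $\lambda$ along $(y,v)\mapsto g_y(v)$ has the form $\lambda+df+b$. Here $f$ is a function, $b$ is a section of the pullback of $T^*Y$, and both have compact support in $Y\times B$. The pullback of $\lambda$ along $(s,v)\mapsto\delta(s)v$ is $\delta^2\lambda$, because $\lambda$ vanishes on radial vectors. Substituting $v=w/\delta$, we obtain
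\[\Gamma_\delta^*\omega=\omega+d\beta,\qquad\beta=\delta^2\,b(y,w/\delta)-2\delta\delta'\,f(y,w/\delta)\,ds.\]

In what follows, $C$ denotes constants which depend only on the family $g_y$. On the support of $\beta$ we have $|w|\leq\delta$. So for $k\leq2$, the derivatives of order $k$ of $b(y,w/\delta)$ and $f(y,w/\delta)$ are bounded by $C\delta^{-k}$. The coefficients $\delta^2$ and $\delta\delta'$ are bounded by $\epsilon\delta$, and their first two derivatives by $C\epsilon$. This gives the pointwise bounds
\[|\beta|\leq C\epsilon\delta,\qquad|\nabla\beta|\leq C\epsilon,\qquad|\nabla^2\beta|\leq C\epsilon/\delta.\]
For small $\epsilon$, the forms $\omega_t=\omega+t\,d\beta$ are therefore symplectic, with uniformly bounded inverses. The vector field $\xi_t$ defined by $\omega_t(\xi_t,\,\cdot\,)=-\beta$ satisfies
\[|\xi_t|\leq C\epsilon\delta,\qquad|\nabla\xi_t|\leq C\big(|\nabla\beta|+|\nabla^2\beta|\,|\beta|\big)\leq C\epsilon.\]
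Decrease $\epsilon$ so that $|\xi_t|\leq\delta$. The flow $\mu_t$ of $\xi_t$ exists for $t\in[0,1]$ and satisfies $\mu_t^*\omega_t=\omega$. We set $\Psi_{\delta,t}=\Gamma_\delta\circ\mu_t$, so that $\Psi_\delta=\Psi_{\delta,1}$ is symplectic.

The flow moves points by at most $\sup\delta$, while $\Gamma_\delta$ preserves $s$ and moves points by at most $2\sup\delta$. This proves (1) and (3). The bound on $\nabla\xi_t$ makes $\mu_1$ uniformly bi-Lipschitz. The partial derivatives of $\delta\,g_y(w/\delta)$ in $w$, $y$ and $s$ are
\[Dg_y(v),\qquad\delta\,\partial_yg_y(v),\qquad\delta'\,\big(g_y(v)-Dg_y(v)v\big),\]
which are uniformly bounded. The same holds with $g_y^{-1}$ in place of $g_y$, and (2) follows. Property (4) is immediate from the formulas.
\end{proof}

\subsection{Proof of Theorem \ref{thm:haupt}}

We first treat $n=16$. Let $\chi\colon\RR\to[0,1]$ be a smooth function which vanishes for $s\leq1/3$ and equals $1$ for $s\geq2/3$. Choose $c>0$ so small that all the functions
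\[\delta_i=c\,\big(\chi+(1-\chi)/i\big),\qquad i=1,2,\ldots,\]
belong to $\mathcal D_\epsilon$. We write $\Psi_c$ for the symplectomorphism associated with the constant function $c$.

For each $t$, the diffeomorphism $\Psi_{c,t}\circ\Theta$ increases $s$ by an amount between $0.9$ and $1.1$. It therefore generates a free, proper and cocompact action of $\ZZ$ on $\widetilde X$. For $t=1$ the generator $\Theta'=\Psi_c\circ\Theta$ is symplectic, and we define the closed symplectic manifold
\[X_{16}'=\widetilde X/\langle\Theta'\rangle.\]
The quotients for $t\in[0,1]$ are the fibres of a proper submersion, so they are all diffeomorphic. For $t=0$ the quotient is the mapping torus $M_\Gamma$ of Proposition \ref{prp:local}, with $B$ embedded in $T^{24}$ as the ball of radius $c$. Hence $X'_{16}\times T^j$ is not diffeomorphic to $X_{16}\times T^j$ for any $j\geq 0$.

It remains to find the homeomorphism. By parts (1) and (2) of Lemma \ref{lma:shrink} and the Arzel\`a--Ascoli theorem, there is a subsequence along which both $\Psi_{\delta_i}$ and $\Psi_{\delta_i}^{-1}$ converge uniformly on compact sets. The limits are inverse to one another, so $\tilde h=\lim\Psi_{\delta_i}$ is a bi-Lipschitz symplectic homeomorphism of $\widetilde X$. By part (3), the map $\Psi_{\delta_i}$ agrees with $\Psi_{c/i}$ on $\{s\leq1/4\}$ and with $\Psi_c$ on $\{s\geq3/4\}$. Using part (1) again, we find
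\[\tilde h=\id\ \text{ on }\{s\leq1/4\},\qquad\tilde h=\Psi_c\ \text{ on }\{s\geq3/4\}.\]
In particular, $\tilde h\circ\Theta=\Theta'\circ\tilde h$ on $\{|s|<1/4\}$. The restriction of $\tilde h$ to $\{-1/4<s<5/4\}$ therefore descends to a map
\[h\colon X_{16}\to X'_{16}\]
which is locally a bi-Lipschitz symplectic homeomorphism.

To see that $h$ is bijective, put $N=\{s\geq0\}$. Then $\tilde h(N)=N$ and $\tilde h(\Theta N)=\Theta'N$. So $\tilde h$ maps $N\setminus\Theta N$ bijectively onto $N\setminus\Theta'N$. The first set meets each $\Theta$-orbit exactly once, and the second meets each $\Theta'$-orbit exactly once.

For $n>16$, we take $X_n'=X'_{16}\times T^{2n-32}$ and the homeomorphism $h\times\id$.\qed

\section{Proof of Theorem \ref{thm:closed}}

For constant $\delta\in(0,\epsilon]$, the symplectomorphism $\Psi_\delta$ of Lemma \ref{lma:shrink} descends to $X_{16}$. Let $\psi_\delta\in\OP{Symp}(X_n)$ be its product with the identity of $T^{2n-32}$. It is smoothly isotopic to the product of the diffeomorphism $\Gamma$ in Proposition \ref{prp:local} with the identity of $S^1\times T^{2n-32}$. Its mapping torus is thus $M_\Gamma\times T^{2n-31}$, which is not diffeomorphic to $X_n\times S^1$. It follows that $\psi_\delta$ is not smoothly isotopic to the identity.

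On the other hand, $\psi_\delta$ depends smoothly on $\delta>0$, so $\psi_\delta^{-1}\psi_\epsilon$ belongs to $\OP{Symp}_0(X_n)$. Since $\psi_\delta^{-1}$ moves no point further than $3\delta$, these maps converge uniformly to $\psi_\epsilon$ as $\delta\to0$.\qed

\section{Open questions}

\begin{quest}
What is the lowest dimension in which Theorem \ref{thm:haupt} has an analogue, and are there simply-connected examples? Our proof needs room for a class of degree $20+11$, and it relies on asphericity in Lemma \ref{lma:flat}.
\end{quest}

\begin{quest}
Are there closed symplectic manifolds which are both diffeomorphic and symplectically homeomorphic, but not symplectomorphic? The invariant used here depends only on the smooth structure, so it cannot distinguish such a pair.
\end{quest}

\begin{quest}
Theorem \ref{thm:haupt} concerns the uniqueness of smoothings and leaves their existence untouched. Is there a closed $C^0$-symplectic manifold which is not symplectically homeomorphic to any smooth symplectic manifold?
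\end{quest}

\begin{thebibliography}{99}

\bibitem{Adams} J. F. Adams, On the groups $J(X)$. IV, \emph{Topology} 5 (1966).

\bibitem{ABK} P. Antonelli, D. Burghelea and P. J. Kahn, The non-finite homotopy type of some diffeomorphism groups, \emph{Topology} 11 (1972).

\bibitem{AMW} M. Atallah, C. Y. Mak and W. Wu, $C^0$-rigidity of the Hamiltonian diffeomorphism group of symplectic rational surfaces, arXiv:2508.20285.

\bibitem{BC} O. Baues and V. Cort\'es, Aspherical K\"ahler manifolds with solvable fundamental group, \emph{Geom. Dedicata} 122 (2006).

\bibitem{BV} J. M. Boardman and R. M. Vogt, Homotopy-everything $H$-spaces, \emph{Bull. Amer. Math. Soc.} 74 (1968).

\bibitem{Buhovsky} L. Buhovsky, Towards the $C^0$ flux conjecture, arXiv:1309.1325.

\bibitem{BHS} L. Buhovsky, V. Humili\`ere and S. Seyfaddini, A $C^0$ counterexample to the Arnold conjecture, \emph{Invent. Math.} 213 (2018).

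\bibitem{BO} L. Buhovsky and E. Opshtein, Some quantitative results in $C^0$ symplectic geometry, \emph{Invent. Math.} 205 (2016).

\bibitem{BL} D. Burghelea and R. Lashof, The homotopy type of the space of diffeomorphisms. I, \emph{Trans. Amer. Math. Soc.} 196 (1974).

\bibitem{CKS} R. Casals, A. Keating and I. Smith, Symplectomorphisms of exotic discs, \emph{J. \'Ec. polytech. Math.} 5 (2018).

\bibitem{CN} F. R. Cohen and J. A. Neisendorfer, Note on desuspending the Adams map, \emph{Math. Proc. Cambridge Philos. Soc.} 99 (1986).

\bibitem{CSS1} D. Crowley, T. Schick and W. Steimle, Harmonic spinors and metrics of positive curvature via the Gromoll filtration and Toda brackets, arXiv:1612.04660.

\bibitem{CSS2} D. Crowley, T. Schick and W. Steimle, The derivative map for diffeomorphism of disks: an example, arXiv:2012.13634.

\bibitem{DRE} G. Dimitroglou Rizell and J. D. Evans, Exotic spheres and the topology of symplectomorphism groups, \emph{J. Topol.} 8 (2015), arXiv:1407.3173.

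\bibitem{Eliashberg} Y. Eliashberg, A theorem on the structure of wave fronts and its application in symplectic topology, \emph{Funct. Anal. Appl.} 21 (1987).

\bibitem{FJ1} F. T. Farrell and L. E. Jones, Negatively curved manifolds with exotic smooth structures, \emph{J. Amer. Math. Soc.} 2 (1989).

\bibitem{FJ2} F. T. Farrell and L. E. Jones, Topological rigidity for compact non-positively curved manifolds, \emph{Proc. Sympos. Pure Math.} 54, Part 3 (1993).

\bibitem{Gromov} M. Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem{HLS} V. Humili\`ere, R. Leclercq and S. Seyfaddini, Coisotropic rigidity and $C^0$-symplectic geometry, \emph{Duke Math. J.} 164 (2015).

\bibitem{KS} R. C. Kirby and L. C. Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Stud. 88, Princeton University Press, 1977.

\bibitem{Lees} J. A. Lees, On the classification of Lagrange immersions, \emph{Duke Math. J.} 43 (1976).

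\bibitem{Milnor} J. Milnor, Microbundles. I, \emph{Topology} 3, suppl. 1 (1964).

\bibitem{OM} Y.-G. Oh and S. M\"uller, The group of Hamiltonian homeomorphisms and $C^0$-symplectic topology, \emph{J. Symplectic Geom.} 5 (2007).

\bibitem{Ravenel} D. C. Ravenel, \emph{Complex cobordism and stable homotopy groups of spheres}, Academic Press, 1986.

\bibitem{Seyfaddini} S. Seyfaddini, A note on $C^0$ rigidity of Hamiltonian isotopies, arXiv:1209.1151.

\bibitem{Thurston} W. P. Thurston, Some simple examples of symplectic manifolds, \emph{Proc. Amer. Math. Soc.} 55 (1976).

\end{thebibliography}

\end{document}
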